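\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{teor}{Theorem}[section]
\newtheorem{remar}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\K}{K\"{a}hler}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Large blow ups of the projective plane]{Constant scalar curvature K\"{a}hler metrics on large blow ups of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a rational surface whose first Chern class is positive on rational curves, every \K\ class $L$ with $0<c_1\cdot L\leq \sqrt{3L^2}$ contains a metric of constant scalar curvature. The hypothesis on the surface holds for all del Pezzo surfaces and for the blow up of the plane at any number of very general points. The exceptional divisors need not be small, and no stability condition is assumed. The constant $3$ cannot be replaced by any number greater than $6$. In the presence of symmetries we reach the whole range of positive scalar curvature.
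\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the blow up of $\PP^2$ at $m$ distinct points $p_1,\ldots,p_m$. We write $H$ for the class of a line and $E_1,\ldots,E_m$ for the exceptional curves. This paper is concerned with the weights $a_i>0$ for which the class
\[
L=H-a_1E_1-\cdots-a_mE_m
\]
contains a constant scalar curvature \K\ (cscK) metric. Arezzo and Pacard asked for a description of these weights, on the blow up of any cscK manifold, in \cite[Problem 1.1]{AP3}. Their gluing construction \cite{AP1,AP2} deals with small weights. With Stoppa's algebraic reading \cite{St} of their balancing condition, it gives the following.

\begin{teor}\label{th:AP}\cite{AP2}
Assume that no three of the points are collinear and that $3\max_i a_i<\sum_i a_i$. Then there is $\e_0>0$ such that $H-\e\sum_i a_iE_i$ contains a cscK metric for all $\e\in(0,\e_0)$.
\end{teor}

To measure how far a class is from this regime, we use the scale invariant quantity
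\[
\T(L):=\frac{(c_1\cdot L)^2}{L^2}.
\]
A cscK metric in $L$ has Calabi energy $32\pi^2\,\T(L)$, and its scalar curvature has the sign of $c_1\cdot L$. The classes in Theorem \ref{th:AP} have $\T$ close to $9$. At the other end, where $\T=0$, are the scalar flat metrics which Kim-LeBrun-Pontecorvo \cite{KLP} and Rollin-Singer \cite{RS} obtained by desingularizing orbifolds. In between are Tian's \K-Einstein metrics on del Pezzo surfaces \cite{Ti}, for which $\T=c_1^2$. Explicit neighborhoods of the anticanonical class were shown to be stable by Dervan \cite{De} and Cheltsov-Martinez-Garcia \cite{CM}. The condition in \cite{CM} concerns degrees $1$ and $2$, and it forces $\T\leq\frac98\,c_1^2$. In a larger region, the controlled cone used by Chen-LeBrun-Weber \cite{CLW}, Zhang and Zhou have recently proved:

\begin{teor}\label{th:ZZ}\cite{ZZ}
Let $L$ be an ample line bundle on a smooth projective surface, with $c_1\cdot L>0$ and $\T(L)<\frac32\,c_1^2$. Then the class of $L$ contains a cscK metric if and only if it is K-polystable with respect to test configurations whose central fiber is normal and log terminal.
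\end{teor}

This criterion, like the general correspondence between cscK metrics and uniform K-stability \cite{Li,MW,Tr}, leaves infinitely many degenerations to be examined. Moreover the controlled cone is empty when $m\geq 9$.

\medskip

Here we prove existence outright, in a range which does not depend on the number of points. A rational curve means an irreducible curve of geometric genus $0$, possibly singular. We consider smooth projective rational surfaces $X$ such that
\begin{equation}\tag{R}
c_1\cdot C>0\quad\mbox{for every rational curve } C\subset X.
\end{equation}
Every del Pezzo surface satisfies (R). So does the blow up of $\PP^2$ at $m$ very general points, for every $m$ (see \S 7). Our main result is the following.

\begin{teor}\label{th:main}
Let $X$ be a rational surface satisfying {\rm (R)}. Then every \K\ class $L$ on $X$ with
\[
c_1\cdot L>0\qquad\mbox{and}\qquad \T(L)\leq 3
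\]
contains a unique constant scalar curvature \K\ metric.
\end{teor}

\begin{remar}
We will see in \S 6 that the statement is false without {\rm (R)}, and that it is false if $3$ is replaced by a number greater than $6$. We do not know the best constant, and we do not determine the full set of cscK classes asked for in \cite{AP3}.
\end{remar}

Symmetries enlarge the range, just as they improve the $\alpha$-invariant in \cite{TY}. For a finite group $G$ of automorphisms of $X$, let $\ell(G)$ be the least cardinality of the $G$-orbit of a point or of a smooth rational curve.

\begin{teor}\label{th:equiv}
Let $X$ be a rational surface satisfying {\rm (R)} and without nonzero holomorphic vector fields, and let $G$ be a finite group of automorphisms of $X$. Then every $G$-invariant rational \K\ class $L$ with $c_1\cdot L>0$ and $\T(L)\leq 3\,\ell(G)$ contains a constant scalar curvature \K\ metric.
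\end{teor}

Both theorems rest on an isoperimetric inequality for divisors. Let $\pi:Y\to X$ be a composition of point blow ups. We omit pull backs from the notation, and we write $A(F)=1+\ord_F(K_{Y/X})$ for the log discrepancy of a prime divisor $F\subset Y$. A \emph{cut} of $L$ is an effective $\R$-divisor $N$ on such a surface $Y$ for which $P:=L-N$ is nef. We set
\[
e(N):=\sum_{F\subset \Supp N}A(F)\,P\cdot F,\qquad k(N):=-K_X\cdot N,
\]
\[
I(N):=e(N)+k(N),\qquad v(N):=L^2-P^2 .
\]
These numbers do not change when $N$ is pulled back to a further blow up. On a toric surface, an invariant cut removes a piece of the moment polygon. In that case $v$ is twice the area removed and $I$ is the lattice length of the boundary removed.

From now on we normalize $L^2=1$ and put $\mu:=c_1\cdot L$, so that $\T(L)=\mu^2$. The theorems follow from three statements, of which the first is the main one.

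\begin{prop}\label{pr:iso}
Let $X$ be a rational surface satisfying {\rm (R)} and assume that $\mu>0$. Then every cut of $L$ satisfies
\[
I\geq\min\Big\{\sqrt{3v},\ \tfrac12\big(\mu+\sqrt v\big),\ \tfrac34\,\mu\Big\}.
\]
If $L$ and the cut are invariant under a finite group $G$ with $\ell:=\ell(G)\geq2$, then
\[
I\geq\min\Big\{\sqrt{3\ell v},\ \tfrac34\,\mu\Big\}.
\]
\end{prop}

The second statement relates cuts to the entropy $\Ent(\nu)$ and the stability invariant $\beta(\nu)$ of a divisorial measure $\nu$. These were introduced by Boucksom-Jonsson \cite{BJ} and are recalled in \S 2.

\begin{prop}\label{pr:slice}
For every divisorial measure $\nu$ there are $\tau\geq0$ and cuts $N_s$ of $L$, for $0\leq s<\tau$, such that $N_0=0$, the function $s\mapsto\sqrt{1-v(N_s)}$ is continuous, concave and nonincreasing, and
\[
\Ent(\nu)\geq 2\int_0^\tau e(N_s)\,ds,\qquad
\beta(\nu)=\Ent(\nu)+2\int_0^\tau\big(k(N_s)-\mu\,v(N_s)\big)\,ds .
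\]
If $L$ and $\nu$ are invariant under a finite group, the cuts can be chosen invariant.
\end{prop}

Formulas of this kind go back to the slope stability of Ross-Thomas \cite{RT}. For valuations they appear in Dervan-Legendre \cite{DL} and Mesquita-Piccione--Witt Nystr\"om \cite{MW}. We include the short proof of the form we need.

The proposition gives $\beta\geq2\int(I-\mu v)\,ds$. The integrand can be negative for deep cuts, and the third statement shows that the earlier cuts make up for this. Define
\[
h(u):=\min\Big\{u,\ \frac12+\frac{u}{2\sqrt3},\ \frac34\Big\}.
\]

\begin{lemma}\label{le:calc}
Let $r:[0,\tau)\to[0,1]$ be continuous, concave and nonincreasing, with $r(0)=1$, and let $u=\sqrt{1-r^2}$. Then
\[
\int_0^\tau h(u)\,ds\geq\frac{501}{500}\int_0^\tau u^2\,ds .
\]
\end{lemma}

We end with some applications, in which $L$ is no longer normalized. In low degree, the stability condition of Theorem \ref{th:ZZ} is always satisfied.

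\begin{corol}\label{co:dP}
On a del Pezzo surface of degree $1$ or $2$, every \K\ class of the controlled cone contains a cscK metric.
\end{corol}

Taking $L=c_1$ in Theorem \ref{th:main}, one also recovers Tian's theorem in degrees $1$, $2$ and $3$. For an arbitrary number of points we have:

\begin{corol}\label{co:gen}
Let $p_1,\ldots,p_m$ be very general. The class $H-\sum_ia_iE_i$ contains a cscK metric whenever $0<a_i\leq\frac13$ for all $i$ and $2\leq\sum_ia_i<3$. If $m\geq9$, the class $H-a\sum_iE_i$ contains a cscK metric whenever
\[
\frac{3-\sqrt{3-18/m}}{m+3}\leq a<\frac3m .
\]
\end{corol}

Finally, when the weights come in groups of nine, the smallness condition of Theorem \ref{th:AP} can be replaced by positivity of the total scalar curvature.

\begin{corol}\label{co:nine}
Let $m$ be a multiple of $9$ and divide the indices into blocks of nine. There are points $p_1,\ldots,p_m\in\PP^2$ such that $H-\sum_ia_iE_i$ contains a cscK metric for all positive rational weights which are constant on each block and satisfy $\sum_ia_i<3$. For each such choice of weights, the points can move in a nonempty open subset of $(\PP^2)^m$.
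\end{corol}

\section{Divisorial measures}

This section fixes notation and states the existence results which we use. On a rational surface, the \K\ classes are exactly the classes of ample $\R$-divisors.

If $\xi$ is a big class on a smooth projective surface and $P$ is the positive part of its Zariski decomposition, then $\vol(\xi)=P^2$ and
\begin{equation}\label{eq:dvol}
\frac{d}{d\e}\Big|_{\e=0}\vol(\xi+\e\eta)=2\,P\cdot\eta
\end{equation}
for every class $\eta$, see \cite{BFJ}. The volume is locally Lipschitz, vanishes outside the big cone, and does not decrease when an effective divisor is added. Its square root is concave on the big cone.

\medskip

A \emph{divisorial measure} is a finite convex combination $\nu=\sum_j\lambda_j\delta_{w_j}$, with $\lambda_j>0$, of Dirac masses at distinct valuations $w_j=c_j\ord_{F_j}$. Here $c_j\geq 0$ and the $F_j$ are prime divisors on some $Y$. The value $c_j=0$ gives the trivial valuation. One sets
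\[
A(w_j):=c_jA(F_j),\qquad \Ent(\nu):=\sum_j\lambda_jA(w_j).
\]
Given numbers $t_j\geq0$ and $s\geq0$, we define the divisor
\begin{equation}\label{eq:Ds}
D_s:=\sum_F\ \max_{j\,:\,F_j=F,\ c_j>0}\ \frac{(s-t_j)_+}{c_j}\ F .
\end{equation}
We put $s_\infty:=t_j$ if $w_j$ is trivial, and $s_\infty:=\infty$ if no $w_j$ is trivial. By \cite{BJ}, the function
\[
S_L(t):=\frac1{L^2}\int_0^{s_\infty}\vol(L-D_s)\,ds
\]
is concave in $t=(t_j)$, and the \emph{energy} of $\nu$ is
\begin{equation}\label{eq:energy}
\|\nu\|_L=\sup_t\Big(S_L(t)-\sum_j\lambda_jt_j\Big).
\end{equation}
It is also proved in \cite{BJ} that the energy is a differentiable function of the ample class $L$. The stability invariant is
\[
\beta(\nu):=\Ent(\nu)+\frac{d}{d\e}\Big|_{\e=0}\|\nu\|_{L+\e K_X}.
\]

The $\alpha$-invariant of $L$ is positive, so there is a constant $C=C(X,L)$ such that $L-xF$ is not big when $x\geq CA(F)$. Hence $S_L(t)\leq t_j+CA(w_j)$ for every $j$. Averaging these inequalities gives
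\begin{equation}\label{eq:alpha}
\|\nu\|_L\leq C\Ent(\nu).
\end{equation}
They also show that the expression in \eqref{eq:energy} tends to $-\infty$ when $\max_jt_j-\min_jt_j$ tends to $\infty$. This expression is unchanged when the same constant is added to all the $t_j$. Therefore the supremum is attained at some $t$ with $\min_jt_j=0$.

\begin{teor}\label{th:YTD}\cite{BJ,Li,MW,Tr}
Let $L$ be an ample $\R$-divisor class. If there is $\delta>0$ such that $\beta(\nu)\geq\delta\|\nu\|_L$ for all divisorial measures $\nu$, then $L$ contains a unique cscK metric.
\end{teor}

For rational classes this combines \cite{BJ} with the work of Li \cite{Li} and Chen-Cheng \cite{CC}. For arbitrary classes, the hypothesis implies uniform K-stability by \cite{BJ}, and uniform K-stability implies the conclusion by \cite[Theorem A]{Tr}; see also \cite{MW}. Neither the hypothesis nor the conclusion is affected by rescaling $L$.

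For Theorem \ref{th:equiv} we need the version with a finite group. The corresponding stability condition was studied in \cite{DP}.

\begin{prop}\label{pr:YTDG}
Assume that $X$ has no nonzero holomorphic vector field, and that $L$ is a rational ample class invariant under a finite group $G$. If there is $\delta>0$ such that $\beta(\nu)\geq\delta\|\nu\|_L$ for all $G$-invariant divisorial measures, then $L$ contains a cscK metric.
\end{prop}

\begin{proof}
Fix a $G$-invariant \K\ form $\omega$ in $L$, and suppose that the K-energy is not coercive on $G$-invariant potentials. The geodesic segment between two invariant potentials is invariant. The compactness argument of \cite{BBJ} therefore produces a nontrivial $G$-invariant geodesic ray of finite energy along which the K-energy does not increase. By \cite{Li}, this ray corresponds to a nonconstant non-Archimedean potential $\phi$ of finite energy, whose non-Archimedean K-energy satisfies $M^{\rm NA}(\phi)\leq0$. The Monge-Amp\`ere measure $\nu$ of $\phi$ is $G$-invariant.

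We now use the following results of \cite{BJ}. The functionals $\|\cdot\|_L$, $\Ent$ and $\beta$ extend to measures of finite energy, and we have $\|\nu\|_L>0$ and $\beta(\nu)=M^{\rm NA}(\phi)$. The measure $\nu$ is a weak limit of divisorial measures whose energies and entropies converge to those of $\nu$. Along any such approximation $\beta$ converges to $\beta(\nu)$.

Average the approximating measures over $G$. Their entropies do not change. Their energies still converge to $\|\nu\|_L$, because the energy is convex and weakly lower semicontinuous. Hence $\beta(\nu)\geq\delta\|\nu\|_L>0$, a contradiction.

So the K-energy is coercive on invariant potentials. The existence proof of \cite{CC} uses coercivity only along the solutions of the continuity path twisted by $\omega$. These solutions are unique, hence $G$-invariant, and the conclusion follows.
\end{proof}

\section{The geometry of the stability invariant}

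We prove Proposition \ref{pr:slice}. Recall that $L^2=1$. Fix a point $t$ with $\min_jt_j=0$ at which the supremum \eqref{eq:energy} is attained. If $L$ and $\nu$ are $G$-invariant, we choose $Y$ so that $G$ acts on it, and we use the concavity of $S_L$ to choose $t$ invariant.

The coefficients of $D_s$ are convex, nondecreasing and zero at $s=0$. Thus $L-D_s$ is big for $s$ in an interval $[0,\tau')$. It is not pseudoeffective for $s>\tau'$, since otherwise convexity would make $L-D_{\tau'}$ big. The number $\tau:=\min\{\tau',s_\infty\}$ is finite. For $s<\tau$, let $P_s$ be the positive part of $L-D_s$, and let $N_s$ be the sum of $D_s$ and of the negative part. Then $N_s$ is a cut of $L$, and
\[
\sqrt{1-v(N_s)}=\vol(L-D_s)^{1/2}
\]
is continuous, concave and nonincreasing, by the properties of the volume listed in \S 2.

For $\e>0$, replace each $t_j$ by $t_j+\e A(w_j)$. This does not change $s_\infty$. By \eqref{eq:Ds}, the coefficient $d$ of a curve $F$ in $D_s$ becomes $(d-\e A(F))_+$. By \eqref{eq:dvol} and dominated convergence, the right derivative of $S_L$ at $\e=0$ is
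\[
2\int_0^\tau\sum_{F\subset\Supp D_s}A(F)\,P_s\cdot F\,ds=2\int_0^\tau e(N_s)\,ds .
\]
Here we used that $P_s$ is orthogonal to the components of the negative part. Since $t$ is a maximum point, this derivative is at most $\sum_j\lambda_jA(w_j)=\Ent(\nu)$. This is the required inequality.

Next, the function $\e\mapsto\|\nu\|_{L+\e K_X}-S_{L+\e K_X}(t)$ has a minimum at $\e=0$, so its derivative vanishes there. The derivative of $(L+\e K_X)^2$ at $0$ is $-2\mu$. Using \eqref{eq:dvol} again, we get
\[
\beta(\nu)-\Ent(\nu)=2\int_0^\tau\big(K_X\cdot P_s+\mu\,P_s^2\big)\,ds .
\]
It remains to substitute $K_X\cdot P_s=k(N_s)-\mu$ and $P_s^2=1-v(N_s)$. \qed

\section{The isoperimetric inequality}

We now prove Proposition \ref{pr:iso}. Let $N\neq0$ be a cut on $Y$, and let $P=L-N$. We write
\[
N_X:=\pi_*N=\sum_in_iC_i\quad(n_i>0),\qquad D:=\sum_iC_i .
\]
The curve $D$ may be empty. For each point $q$ blown up by $\pi$, possibly infinitely near, let $\mathcal E_q$ be the total transform on $Y$ of its exceptional curve, and let $x_q:=P\cdot\mathcal E_q\geq0$. If $q$ lies over $p$, then $\mathcal E_p-\mathcal E_q$ is effective, so $x_q\leq x_p$. We have
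\[
K_{Y/X}=\sum_q\mathcal E_q,\qquad N=N_X+R,\qquad\mbox{where}\quad R:=\sum_qx_q\,\mathcal E_q .
\]
Set $\Sigma:=\sum_qx_q^2=R\cdot P$. For $p\in X$, let $\Sigma_p$ be the part of this sum coming from $p$ and the points over it. Since $v=2N\cdot P+N^2$, we obtain
\begin{equation}\label{eq:v}
v=2N\cdot P+N_X^2-\Sigma=2N_X\cdot P+N_X^2+\Sigma .
\end{equation}

\subsection{Analysis near a point}

The next lemma is Corti's inequality \cite{Co}. We need it for real multiplicities, so we recall the argument.

\begin{lemma}\label{le:corti}
Let $\Gamma_1,\Gamma_2$ be smooth transverse germs of curves at $p\in X$, and let $0\leq b_1,b_2\leq n$. Assume that a prime divisor $F\subset Y$ with $\pi(F)=\{p\}$ satisfies
\[
\ord_F(b_1\Gamma_1+b_2\Gamma_2+R)\geq nA(F).
\]
Then $\Sigma_p\geq4(n-b_1)(n-b_2)$.
\end{lemma}

\begin{proof}
We use induction on the number of blow ups needed to extract $F$. Let $x:=x_p$. We have $\ord_F\Gamma_i\leq A(F)$ and $\ord_FR\leq x\ord_F(K_{Y/X})\leq xA(F)$. Hence
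\[
b:=b_1+b_2+x-n\geq0 .
\]
If $b\geq n$, then $x\geq(n-b_1)+(n-b_2)$, and already $x^2\geq4(n-b_1)(n-b_2)$.

Assume that $b<n$. Let $X'$ be the blow up of $X$ at $p$, with exceptional curve $F'$, and let $\Gamma_i'$ be the strict transforms. Denoting by $A'$ the log discrepancy over $X'$, the hypothesis reads
\[
\ord_F\big(b_1\Gamma_1'+b_2\Gamma_2'+bF'+(R-x\,\mathcal E_p)\big)\geq nA'(F).
\]
As $b<n$, we have $F\neq F'$. So $F$ lies over a point $q\in F'$, and by symmetry we may assume that $q\notin\Gamma_2'$. If $q\notin\Gamma_1'$ as well, we replace $\Gamma_1'$ by any smooth germ at $q$ transverse to $F'$, which preserves the inequality. The inductive hypothesis at $q$ gives
\[
\Sigma_p\geq x^2+4(n-b_1)(n-b)=\big(x-2(n-b_1)\big)^2+4(n-b_1)(n-b_2). \qedhere
\]
\end{proof}

Suppose that $R\neq0$, and let $n'$ be the largest of the ratios $\ord_F(R)/A(F)$. As $\Supp R\subset\Supp N$, we have $\Sigma=R\cdot P\leq n'e$. The lemma with $b_1=b_2=0$ gives $\Sigma\geq4n'^2$. Therefore
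\begin{equation}\label{eq:Sigma}
\Sigma\leq\tfrac14\,e^2,
\end{equation}
which also holds when $R=0$.

\subsection{Reduction to trees of rational curves}

Starting from $X$, blow up repeatedly the points where the reduced total transform of $D$ does not have simple normal crossings. This produces a surface $Y_0$, on which the reduced total transform $\Delta$ has simple normal crossings. We may assume that $\pi$ factors through $Y_0$.

\begin{lemma}\label{le:adj}
We have
\[
e\geq\sum_{F\subset\Delta}A(F)\,P\cdot F\qquad\mbox{and}\qquad I\geq\mu+(K_{Y_0}+\Delta)\cdot P,
\]
where the sum runs over the components of $\Delta$, pulled back to $Y$.
\end{lemma}

\begin{proof}
If a $\pi$-exceptional curve $F\subset Y$ is not contained in $\Supp N$, then $0\leq P\cdot F=-N\cdot F\leq0$. Hence $e=\Theta\cdot P$, where $\Theta=\sum A(F)F$ is summed over the components of $N$ and all the $\pi$-exceptional curves. The pair $(Y_0,\Delta)$ is log canonical, so $\Theta$ is at least the pull back of
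\[
K_{Y_0/X}+\Delta=\sum_{F\subset\Delta}A(F)F .
\]
This gives the first inequality. The second follows by adding $k=\mu+K_X\cdot P$.
\end{proof}

We will use the following consequence of the Riemann-Roch formula. If $Z\neq0$ is an effective divisor on the rational surface $Y_0$, then $h^2(K_{Y_0}+Z)=h^0(-Z)=0$, and so
\begin{equation}\label{eq:RR}
h^0(K_{Y_0}+Z)\geq1+\tfrac12\,(K_{Y_0}+Z)\cdot Z .
\end{equation}
Suppose that $\Delta$ contains a curve of positive genus or a cycle of curves. Two curves meeting twice count as a cycle. Taking this curve or cycle for $Z$, we see that $K_{Y_0}+\Delta$ is linearly equivalent to an effective divisor. Lemma \ref{le:adj} then gives $I\geq\mu$, and Proposition \ref{pr:iso} holds.

For the rest of the section we can therefore assume that \emph{$\Delta$ is a disjoint union of trees of smooth rational curves}. Such trees also govern the study of cylinders in del Pezzo surfaces \cite{CPW}. All the $C_i$ are now rational, and (R) gives
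\begin{equation}\label{eq:k}
k_i:=-K_X\cdot C_i\geq1,\qquad k=\sum_ik_in_i\geq\sum_in_i\geq0 .
\end{equation}
When $C_i$ is smooth, $C_i^2=k_i-2$.

\subsection{Analysis when $D$ has simple normal crossings}

\begin{lemma}\label{le:snc}
If $Y_0=X$, then $I\geq\sqrt{3v}$. If moreover $L$ and $N$ are $G$-invariant, then $I\geq\sqrt{3\,\ell(G)\,v}$.
\end{lemma}

\begin{proof}
Let $n>0$ be the largest of the ratios $\ord_F(N)/A(F)$ for $F\subset Y$. Then $n_i\leq n$ for all $i$, and $N\cdot P\leq ne$. By \eqref{eq:v},
\begin{equation}\label{eq:Q}
v\leq2nI-Q,\qquad\mbox{where}\quad Q:=2nk-N_X^2+\Sigma .
\end{equation}
We claim that $Q\geq3n^2$. Since
\[
2nk_in_i-(k_i-2)n_i^2=k_in_i(2n-n_i)+2n_i^2\geq2nn_i+n_i^2,
\]
we have
\begin{equation}\label{eq:graph}
Q\geq\sum_i(2nn_i+n_i^2)-2\sum_{\{i,j\}}n_in_j+\Sigma ,
\end{equation}
where the second sum runs over the edges of the dual graph of $D$.

In each tree of this graph choose a root, which is either one vertex or two adjacent vertices. Every other vertex $i$ has exactly one edge $\{i,j\}$ leading towards the root, and
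\[
2nn_i+n_i^2-2n_in_j\geq0 .
\]
Thus \eqref{eq:graph} remains true if we keep only $\Sigma$ and the terms of the roots. A root $\{1,2\}$ contributes
\[
2n(n_1+n_2)+(n_1-n_2)^2\geq0 .
\]
A root $\{1\}$ contributes the same expression with $n_2=0$.

Let $F$ be a curve for which the maximum $n$ is attained. If $F$ is the strict transform of a component of $D$, we take this component as a root, and it contributes $3n^2$. Otherwise $\pi(F)$ is a point $p$. If $p\in D$, we take as a root the one or two components through $p$. In every case let $n_1,n_2$ be the coefficients of the components through $p$, a missing component being replaced by an auxiliary germ with coefficient $0$. By Lemma \ref{le:corti}, the root and $\Sigma_p$ together contribute at least
\[
2n(n_1+n_2)+(n_1-n_2)^2+4(n-n_1)(n-n_2)=3n^2+(n-n_1-n_2)^2 .
\]
This proves the claim. Now \eqref{eq:Q} gives $v\leq2nI-3n^2\leq I^2/3$, and $I\geq0$ by \eqref{eq:k}.

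Assume that the data are $G$-invariant, and let $\ell=\ell(G)$. If $\pi(F)$ is a point outside $D$, its orbit has at least $\ell$ points, and each of them contributes at least $3n^2$. Otherwise $\pi(F)$ lies in a connected component $T$ of $D$. A group acting on a finite tree preserves a vertex or an edge. Hence the stabilizer of $T$ preserves a smooth rational curve or fixes a point, and $T$ has at least $\ell$ distinct translates. We choose a root as above in each of them. In both cases $Q\geq3\ell n^2$, and therefore $v\leq I^2/(3\ell)$.
\end{proof}

\subsection{Analysis when $D$ does not have simple normal crossings}

\begin{lemma}\label{le:sing}
If $Y_0\to X$ consists of at least two blow ups, then $I\geq\frac34\mu$. If it consists of exactly one, then $I\geq\frac12(\mu+\sqrt v)$.
\end{lemma}

\begin{proof}
Let $F\subset Y_0$ be a $(-1)$-curve contracted in $X$. It comes from the blow up of a point at which the total transform of $D$ did not have simple normal crossings, and no point of $F$ was blown up afterwards. So the branches at that point were smooth, with distinct tangents. They belonged to distinct components, because $\Delta$ has no cycle. Hence there were at least three of them.

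Let $B_1,B_2,B_3$ be three other components of $\Delta$ meeting $F$. They are pairwise disjoint, again because $\Delta$ has no cycle. For $Z:=2F+B_1+B_2+B_3$, adjunction gives
\[
(K_{Y_0}+Z)\cdot F=-1-2+3=0,\qquad(K_{Y_0}+Z)\cdot B_i=-2+2=0 .
\]
By \eqref{eq:RR}, $K_{Y_0}+Z$ is linearly equivalent to an effective divisor. Since $Z\leq\Delta+F$, Lemma \ref{le:adj} yields
\begin{equation}\label{eq:mux}
I\geq\mu-P\cdot F .
\end{equation}
Among the $(-1)$-curves of $Y_0$ contracted in $X$, choose $F$ so that $x:=P\cdot F$ is least.

Assume that there are at least two blow ups. Then either there are two such $(-1)$-curves, each of log discrepancy at least $2$, or $F$ comes from an infinitely near point and $A(F)\geq3$. In both cases Lemma \ref{le:adj} and \eqref{eq:k} give $I\geq e\geq3x$. Together with \eqref{eq:mux}, this implies that $4I\geq3\mu$.

Assume now that there is only one blow up. The strict transform $\tilde C_i\subset Y_0$ of each $C_i$ meets $F$ at most once. As $\Delta$ has no cycle, the $C_i$ are smooth and $C_i\cdot C_j\leq1$ for $i\neq j$. Therefore
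\[
N_X^2\leq\sum_i(k_i-2)n_i^2+2\sum_{i<j}n_in_j\leq k^2 .
\]
Lemma \ref{le:adj} reads $e\geq2x+\sum_iP\cdot\tilde C_i$. Hence $P\cdot C_i\leq P\cdot\tilde C_i+x\leq e-x$, and \eqref{eq:k} gives
\[
N_X\cdot P\leq k\,(e-x).
\]
Since $e\geq2x$, \eqref{eq:Sigma} gives $\Sigma\leq(e-x)^2$. Inserting these three bounds in \eqref{eq:v}, we find
\[
v\leq(k+e-x)^2=(I-x)^2 .
\]
Thus $I\geq x+\sqrt v$, and it remains to add \eqref{eq:mux}.
\end{proof}

Lemmas \ref{le:snc} and \ref{le:sing} prove the first inequality of Proposition \ref{pr:iso}. In the invariant case, the set of points of $X$ where $D$ does not have simple normal crossings is $G$-invariant. If $\ell(G)\geq2$ it cannot be a single point, so the case of exactly one blow up does not occur. This proves the second inequality. \qed

\section{Putting the estimates together}

We first prove Lemma \ref{le:calc}. For $r\in[0,1]$ put $u=\sqrt{1-r^2}$ and
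\[
\psi(r):=h(u)-\tfrac{501}{500}\,u^2 .
\]
The function $h$ changes formula at $u_1=\sqrt3/(2\sqrt3-1)=0.7029\ldots$ and at $\sqrt3/2$. Let us move the first of these points to $1/\sqrt2$. This changes $h(u)$ by less than $0.003$, on an interval of values of $r$ of length less than $0.005$. With the substitution $r=\cos\theta$, the integral of the modified function over $0\leq r\leq1$ is
\[
\Big(\frac\pi8-\frac14\Big)+\frac{\sqrt2-1}4+\frac1{2\sqrt3}\Big(\frac\pi{24}+\frac14-\frac{\sqrt3}8\Big)+\frac38=0.6687\ldots
\]
Hence $\int_0^1h(u)\,dr>0.668=\frac{501}{500}\cdot\frac23$. As $\int_0^1u^2\,dr=\frac23$, this says that $\int_0^1\psi\,dr>0$. Moreover $h(u)/u^2$ decreases from $\infty$ to $\frac34$. So there is $r_0\in(0,1)$ such that $\psi\leq0$ on $[0,r_0]$ and $\psi\geq0$ on $[r_0,1]$.

Let $r(s)$ be as in the lemma. The interval on which $r(s)=1$ contributes nothing, because $\psi(1)=0$. On the remaining interval $r$ is strictly decreasing, and we use it as the variable of integration. By concavity, the density $g=|ds/dr|$ is a nondecreasing function of $r$. It remains so when it is extended by $0$ below the range of $r(s)$. Therefore
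\[
\int_0^\tau\psi(r(s))\,ds=\int_0^1\psi\,g\,dr\geq g(r_0)\int_0^1\psi\,dr\geq0,
\]
which proves Lemma \ref{le:calc}.

\medskip

We can now prove Theorem \ref{th:main}. Here $0<\mu\leq\sqrt3$, so Proposition \ref{pr:iso} gives
\begin{equation}\label{eq:Ih}
I\geq\mu\,h(\sqrt v)
\end{equation}
for every cut. Let $\nu$ be a divisorial measure, let $N_s$ be the cuts of Proposition \ref{pr:slice}, and set $J:=\int_0^\tau v(N_s)\,ds$. By Proposition \ref{pr:slice}, \eqref{eq:Ih} and Lemma \ref{le:calc},
\begin{equation}\label{eq:b1}
\beta(\nu)\geq2\int_0^\tau\big(I(N_s)-\mu\,v(N_s)\big)\,ds\geq\frac\mu{250}\,J .
\end{equation}
Choose $c>0$ such that $cL-K_X$ is nef. For every cut, $k\geq-c\,L\cdot N\geq-c\,v$, because $v=(L+P)\cdot N$. Thus Proposition \ref{pr:slice} also gives
\begin{equation}\label{eq:b2}
\beta(\nu)\geq\Ent(\nu)-2(c+\mu)\,J .
\end{equation}
We eliminate $J$ between \eqref{eq:b1} and \eqref{eq:b2}, and we use \eqref{eq:alpha}. The result is
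\[
\Big(1+\frac{500\,(c+\mu)}{\mu}\Big)\,\beta(\nu)\geq\Ent(\nu)\geq C^{-1}\|\nu\|_L .
\]
The constants do not depend on $\nu$, so Theorem \ref{th:YTD} applies. This proves Theorem \ref{th:main}.

In Theorem \ref{th:equiv} we may assume that $\ell(G)\geq2$, the other case being covered by Theorem \ref{th:main}. Since $\mu\leq\sqrt{3\ell(G)}$, the second part of Proposition \ref{pr:iso} gives \eqref{eq:Ih} for invariant cuts. The argument above then applies to all $G$-invariant divisorial measures, and we conclude by Proposition \ref{pr:YTDG}. \qed

\section{Understanding the hypotheses}

From now on $L$ is not normalized.

\medskip

We begin with the bound on $\T$. The blow up of $\PP^2$ at three noncollinear points satisfies (R). By a computation of LeBrun-Simanca \cite{LS}, the Futaki invariant of $H-\sum_ia_iE_i$ on this surface vanishes only when $a_1=a_2=a_3$ or $a_1+a_2+a_3=1$. Hence there are \K\ classes without cscK metric arbitrarily close to $c_1$, and $\T(c_1)=6$. So the best constant in Theorem \ref{th:main} lies between $3$ and $6$.

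\medskip

Condition (R) restricts the position of the points, and some such restriction is needed even in the absence of holomorphic vector fields. Blow up a large number $m$ of points on a smooth conic, whose strict transform is $C=2H-\sum_iE_i$. Let $a=7/(4m)$ and
\[
L=H-a\sum_iE_i=(1-2a)H+aC .
\]
This class is ample, since $L\cdot C=\frac14$ and $L\cdot E_i=a$. As $m$ tends to $\infty$, we have $c_1\cdot L=\frac54$ and $L^2\to1$, so $\T(L)\to\frac{25}{16}<3$.

The class $L-sC$ is nef for $0\leq s\leq a$, and its positive part is $(1-2s)H$ for $a\leq s\leq\frac12$. The computation of \S 3 shows that the invariant $\beta$ of the Dirac mass at $\ord_C$ tends to
\[
1+2\int_0^{1/2}\Big(-3(1-2s)+\frac54(1-2s)^2\Big)\,ds=-\frac1{12}.
\]
The positive parts are semiample and piecewise linear in $s$, so $\ord_C$ defines a test configuration. Its Donaldson-Futaki invariant is a positive multiple of $\beta$ by \cite{DL}. By \cite{Do}, the class $L$ contains no cscK metric when $m$ is large.

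\section{Examples}

{\bf Example 1: del Pezzo surfaces.} Here $c_1$ is ample, so (R) holds and $c_1\cdot L>0$ for every \K\ class. If $c_1^2\leq2$, the inequality $\T(L)<\frac32\,c_1^2$ which defines the controlled cone implies that $\T(L)<3$. This proves Corollary \ref{co:dP}.

\medskip

{\bf Example 2: points on a cubic.} Let $\Gamma\subset\PP^2$ be a smooth cubic, with the group law whose origin is a flex. Choose distinct points $p_i\in\Gamma$ such that
\begin{equation}\label{eq:indep}
\sum_im_ip_i\neq0\quad\mbox{for all integers } m_i\geq0 \mbox{ which are not all zero.}
\end{equation}
Then the blow up satisfies (R). Indeed, the strict transform of $\Gamma$ represents $c_1$ and is not rational. A rational curve $C$ with $c_1\cdot C\leq0$ would therefore be disjoint from it. Such a curve would be the strict transform of a plane curve meeting $\Gamma$ only at the points $p_i$, and this contradicts \eqref{eq:indep}.

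\medskip

{\bf Example 3: very general points.} Fix a nonzero integral class $\gamma=dH-\sum_im_iE_i$ with $c_1\cdot\gamma\leq0$. Consider the configurations of distinct points for which $\gamma$ is represented by an effective divisor with rational components. They form a Zariski closed set, because rational curves specialize to unions of rational curves. By Example 2 this set is proper. Hence (R) holds outside a countable union of proper subvarieties.

Let the points be very general, and assume that $0<a_i\leq\frac13$ and $\sigma:=\sum_ia_i<3$. Then $L=H-\sum_ia_iE_i$ is a convex combination of the nef classes $H-\frac13\sum_{i\in\Lambda}E_i$ with $|\Lambda|\leq9$. At least one of the classes which occur has $|\Lambda|\leq8$, and such a class is positive on every curve other than the $E_i$. Since $L\cdot E_i>0$ and $L^2\geq1-\sigma/3>0$, the class $L$ is ample. Moreover
\[
\T(L)\leq\frac{(3-\sigma)^2}{1-\sigma/3}=3(3-\sigma),
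\]
which is at most $3$ when $\sigma\geq2$.

For equal weights, the inequality $\T(L)\leq3$ reads $m(m+3)a^2-6ma+6\leq0$. When $m\geq9$, it holds for $a$ between the smaller root of this polynomial and $3/m$. This proves Corollary \ref{co:gen}.

\medskip

{\bf Example 4: orbits of nine points.} Let $\Gamma$ be the Fermat cubic and let $\zeta=e^{2\pi i/3}$. Let $G\cong(\mathbb Z/3)^2$ be the group generated by
\[
[z_1:z_2:z_3]\mapsto[z_2:z_3:z_1]\qquad\mbox{and}\qquad[z_1:z_2:z_3]\mapsto[z_1:\zeta z_2:\zeta^2z_3].
\]
It acts on $\Gamma$ as the group of translations by $3$-torsion points. Choose points $q_1,\ldots,q_{m/9}\in\Gamma$ which are linearly independent over $\mathbb Z$, and let $X$ be the blow up of their orbits $O_1,\ldots,O_{m/9}$. Condition \eqref{eq:indep} holds, so $X$ satisfies (R). In particular no three of the points are collinear, and $X$ has no nonzero holomorphic vector field.

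The group $G$ has no fixed point on $\PP^2$, hence none on $X$. It preserves no smooth rational curve either, because a group of odd order acts on $\PP^1$ through a cyclic group and so has a fixed point. As $G$ is a $3$-group, it follows that $\ell(G)\geq3$.

Give the weight $b_j>0$ to the points of $O_j$, and assume that $\sigma:=9\sum_jb_j<3$. The corresponding class is
\[
L=\Big(1-\frac\sigma3\Big)H+\sum_jb_j\Big(3H-\sum_{p_i\in O_j}E_i\Big).
\]
The classes in the last sum are nef and $L\cdot E_i>0$, so $L$ is ample. Since $b_j\leq\sigma/9$, we have $L^2\geq1-\sigma^2/9$, and therefore
\[
\T(L)\leq9\,\frac{3-\sigma}{3+\sigma}<9\leq3\,\ell(G).
\]
When the weights are rational, Theorem \ref{th:equiv} provides a cscK metric in $L$. In the absence of holomorphic vector fields, cscK metrics persist under small deformations of the complex structure \cite{LS}, so the points can be moved in an open set. This proves Corollary \ref{co:nine}.

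\end{document}
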